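\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The negative cone in dimension four: admissible metrics and the Hitchin--Thorpe inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The existence theory for the fully nonlinear Yamabe and Loewner--Nirenberg problems of negative curvature type starts from a metric $g$ whose Schouten tensor satisfies $\lambda(-g^{-1}A_g)\in\Gamma$. We study which closed four-manifolds carry such a metric. For $\Gamma\subseteq\Gamma_2^+$, the strict Hitchin--Thorpe inequality $2\chi>3|\tau|$ is necessary. We prove a converse for the smallest cone: every closed simply connected smooth four-manifold with $2\chi>3|\tau|$ and $b_2\neq1$ is homeomorphic to one with negative definite Schouten tensor. Moreover, the standard four-sphere carries such a metric, as does every Dehn filling of a hyperbolic four-manifold with torus cusps, however short the filling curves. The proof uses an explicit anisotropic neck, which allows collapsed elliptic fibrations to be inserted into real and complex hyperbolic cusps.
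\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A basic question about any curvature condition is which manifolds can satisfy it. For conditions of negative type, the classical answers lie at two extremes. Negative sectional curvature forces a closed manifold to be aspherical. Negative Ricci curvature imposes no restriction in dimensions at least three, by the theorems of Gao \& Yau \cite{GY} and Lohkamp \cite{Loh}. The same question for the Schouten tensor determines where the fully nonlinear conformal equations of negative curvature type can be posed.

In this paper we answer this question for simply connected four-manifolds up to homeomorphism, with the single exception of $\CP$. The answer is that the only obstruction is the one given by the Gauss--Bonnet and signature formulas.

We first fix notation. The Schouten tensor of a four-dimensional metric $g$ is
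\[
A_g=\tfrac12\big(\Ric_g-\tfrac16R_g\,g\big).
\]
Let $\sigma_k$ be the elementary symmetric polynomials on $\R^4$ and let $\Gamma_k^+=\{\sigma_1,\dots,\sigma_k>0\}$, so that $\Gamma_4^+\subset\dots\subset\Gamma_1^+$. The equations in question are
\begin{equation}\label{eq}
f(\lambda(-g^{-1}A_g))=\tfrac12,\qquad \lambda(-g^{-1}A_g)\in\Gamma,
\end{equation}
where $\lambda$ denotes eigenvalues, $\Gamma$ is a symmetric convex cone with $\Gamma_4^+\subseteq\Gamma\subseteq\Gamma_1^+$, and $f$ is a defining function as in \cite{DNa}. The main examples are multiples of $\sigma_k^{1/k}$ on $\Gamma_k^+$.

We call $g$ \emph{admissible} if $A_g$ is negative definite. Such a metric satisfies the cone condition in \eqref{eq} for every $\Gamma$ at once. It also satisfies
\[
\tfrac12R_g\,g<\Ric_g<\tfrac16R_g\,g<0,
\]
so its Ricci curvature is negative and pointwise strictly $\frac13$-pinched.

On a closed oriented four-manifold with Euler characteristic $\chi$ and signature $\tau$, the Gauss--Bonnet and signature formulas \cite[Chapter 6]{Besse} give
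\begin{equation}\label{GB}
2\chi\pm3\tau=\frac1{2\pi^2}\int|W^\pm|^2\,dv_g+\frac1{\pi^2}\int\sigma_2(\lambda(-g^{-1}A_g))\,dv_g .
\end{equation}
Thus $\lambda(-g^{-1}A_g)\in\Gamma_2^+$ implies the strict Hitchin--Thorpe inequality $2\chi>3|\tau|$.

One might expect much stronger obstructions. In dimension three, $\lambda(-g^{-1}A_g)\in\Gamma_2^+$ implies negative sectional curvature. So does $A_g<0$ for a locally conformally flat metric in any dimension. Our first result shows that dimension four is different.

\begin{thm}\label{A}
The following smooth manifolds carry metrics with negative definite Schouten tensor:
\begin{enumerate}
\item every Dehn filling of a complete finite-volume hyperbolic four-manifold whose cusp sections are three-tori;
\item the standard sphere $S^4$;
\item $\#^k(S^2\times S^2)$ for $k\geq1$, and $a\CP\#b\CPb$ whenever $a\leq 2b$ and $b\leq2a$.
\end{enumerate}
\end{thm}

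Here a Dehn filling attaches $T^2\times D^2$ to each cusp by an arbitrary diffeomorphism. Our main result is the following classification.

\begin{thm}\label{B}
Let $X$ be a closed simply connected smooth four-manifold with $b_2(X)\neq1$. The following are equivalent:
\begin{enumerate}
\item $2\chi(X)>3|\tau(X)|$;
\item $X$ is homeomorphic to a smooth manifold carrying a metric with $\lambda(-g^{-1}A_g)\in\Gamma_2^+$;
\item $X$ is homeomorphic to a smooth manifold carrying a metric with negative definite Schouten tensor.
\end{enumerate}
\end{thm}

The hypothesis $b_2\ne1$ excludes only the homeomorphism type of $\CP$, which we do not decide. Nor do we decide which smooth structures occur, beyond those in Theorem \ref{A}. If the fundamental group is unrestricted, there is no exception at the level of characteristic numbers.

\begin{cor}\label{C}
Let $2\leq k\leq4$. A pair of integers $(\chi,\tau)$ is realised by a closed connected oriented four-manifold with $\lambda(-g^{-1}A_g)\in\Gamma_k^+$ if and only if $\chi\equiv\tau \pmod 2$ and $2\chi>3|\tau|$.
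\end{cor}

\begin{rmk}
The existence theory for \eqref{eq} applies to all of these metrics. Their conformal classes contain Lipschitz viscosity solutions of the $\sigma_k$-Yamabe problem in the negative cone for every $k$ \cite{GV,LN}. On each of their smooth proper subdomains, the fully nonlinear Loewner--Nirenberg problem has a viscosity solution for every $(f,\Gamma)$ \cite[Theorem 1.7]{DNb}.
\end{rmk}

By \eqref{GB}, an example with $2\chi+3\tau=1$ has bounded $\int|W^+|^2$ and bounded $\int\sigma_2$, however large its topology. Almost all of the topology must therefore be added at almost no cost to either integral. We start from finite-volume Einstein spaces and add topology deep inside their cusps. Three issues arise.
\begin{enumerate}
\item A filling curve must be long relative to the curvature scale, whereas the curves that kill the fundamental group are short. We find an admissible neck along which two circles shrink relative to the curvature scale while the third grows. This removes every length condition.
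\item Nodal fibres must be created with their monodromy. We insert exact Taub--NUT--AdS metrics along short closed geodesics.
\item Many nodal fibres, with different vanishing cycles, must be enclosed by one convex boundary. We join them by thin bands along which the conformal structure of the torus fibre changes rapidly.
\end{enumerate}

We now turn to earlier work. Gursky \& Viaclovsky \cite{GV} began the study of \eqref{eq} on closed manifolds, taking a metric in the cone as a hypothesis. On manifolds with boundary, Duncan \& Nguyen \cite{DNb} reduced the Loewner--Nirenberg problem to the existence of such a metric, and constructed one in every conformal class when $\Gamma\supseteq\Gamma_2^+$ in dimension four; see also Yuan \cite{Yuan}. Their Liouville theorem \cite{DNa} shows that $k\geq2$ is, in dimension four, exactly the range in which local boundary estimates fail. Fang \& Gursky \cite{FG} found topological obstructions to complete conformal metrics in the negative cone when the background lies in the positive cone. In the positive cone itself, the four-dimensional existence question is governed by the theorem of Chang, Gursky \& Yang \cite{CGY}.

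The standard closed examples in the negative cone are negative Einstein manifolds. They include K\"ahler--Einstein surfaces, the long Dehn fillings of Anderson \cite{And} and Bamler \cite{Bam}, and the manifolds of Fine \& Premoselli \cite{FP}. We know of no earlier example on $S^4$, even for $\Gamma_2^+$.

Several of our ingredients are borrowed. Hyperbolic links were used to produce negative Ricci curvature in dimension three by Gao \& Yau \cite{GY} and Brooks \cite{Bro}. Our starting spaces are the link complement of Ivan\v si\'c \cite{Iv1,Iv2}, as described by Martelli \cite{Mar}, and a ball quotient of Hirzebruch \cite{Hir}. The use of Taub--NUT bubbles for collapsed nodal fibres follows Gross \& Wilson \cite{GW}. The resolution of $\Z_2$ points is an explicit instance of the desingularisation studied by Biquard \cite{Biq}.

The paper is organised as follows. Section \ref{s2} constructs the neck and proves a gluing result. Section \ref{s3} constructs the pieces to be glued in. Section \ref{s4} contains the topological arguments and the proofs of the results above.

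\section{Necks and gluing}\label{s2}

Admissibility is invariant under scaling and open in $C^2$, and it holds for Einstein metrics of negative scalar curvature. We often use openness in the following way. If two families of metrics converge on a compact region, in local covers, to the same admissible metric, then they can eventually be spliced there with a fixed cut-off function.

Let $T^2=\R^2/\Z^2$ have coordinates $(x_2,x_3)$. We use the following torus bundles over the circle:
\begin{align*}
N_n&=(\R\times T^2)/\big((x_1,x_2,x_3)\sim(x_1+1,x_2,x_3-nx_2)\big),\qquad n\in\Z,\\
N_-&=(\R\times T^2)/\big((x_1,x_2,x_3)\sim(x_1+1,-x_2,-x_3)\big).
\end{align*}
Thus $N_0=T^3$, and translation in $x_3$ makes $N_n$ a circle bundle of Euler number $\pm n$ over a torus. Put
\[
\theta_1=dx_1,\qquad\theta_2=dx_2,\qquad\theta_3=dx_3+nx_1\,dx_2,
\]
with $n=0$ on $N_-$, where $\theta_2$ and $\theta_3$ are defined up to sign. For $\ell\in(0,\infty)^3$ put $\nu(\ell)=|n|\ell_3/(\ell_1\ell_2)$. A small universal constant $\nu_0>0$ is fixed in Section \ref{neck}.

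\begin{defn}
A metric has a \emph{collar with parameter $\ell$} along a boundary component $N\in\{N_n,N_-\}$ if $\nu(\ell)\leq\nu_0$ and, near $N=\{r=0\}$, it is a constant multiple of
\[
dr^2+e^{2r}\big(\ell_1^2\theta_1^2+\ell_2^2\theta_2^2+\ell_3^2\theta_3^2\big).
\]
The collar is \emph{convex} if $\partial_r$ points outwards, and \emph{concave} if it points inwards.

A compact manifold $W$ is \emph{collapsible} along some of its boundary components if it has admissible metrics $g_\ep$, for small $\ep>0$, with the following properties. Along each chosen component there is a convex collar whose parameter stays bounded and satisfies $\ell_1\ell_2\ell_3\to0$ as $\ep\to0$. Along every other component there is a concave collar.
\end{defn}

The aim of this section is the following result.

\begin{prop}\label{glue}
Let $W$ be collapsible along $N^1,\dots,N^m$. Let $X_1,\dots,X_m$ be disjoint admissible manifolds or orbifolds such that $X_j$ has a concave collar along a copy of $N^j$. Then $W\cup X_1\cup\dots\cup X_m$ has an admissible metric. It is homothetic to the given metric on each $X_j$ and to some $g_\ep$ on $W$.
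\end{prop}

We compute the curvature of homogeneous metrics in Section \ref{hom} and prove the proposition in Section \ref{neck}. In Section \ref{cusps} we show that cusps provide concave collars.

\subsection{Homogeneous metrics}\label{hom}

Consider
\begin{equation}\label{ansatz}
g=e^{2u_0(r)}dr^2+\sum_{i=1}^3e^{2u_i(r)}\theta_i^2 .
\end{equation}
Put $p_\alpha=u_\alpha'$, $\ell_i=e^{u_i-u_0}$ and $\nu=\nu(\ell)$. The Ricci tensor is diagonal, with eigenvalues $-e^{-2u_0}\rho_\alpha$, where
\begin{align*}
\rho_0&=\sum_{i=1}^3\big(p_i'+p_i(p_i-p_0)\big),\\
\rho_i&=p_i'+p_i(p_1+p_2+p_3-p_0)+\tfrac12\epsilon_i\nu^2,\qquad(\epsilon_1,\epsilon_2,\epsilon_3)=(1,1,-1).
\end{align*}
The terms without $\nu$ are those of a multiply warped product, and the terms in $\nu$ are the intrinsic Ricci curvature of the slices. The metric is admissible exactly when
\[
a_\alpha:=6\rho_\alpha-(\rho_0+\rho_1+\rho_2+\rho_3)>0\qquad\text{for }\alpha=0,1,2,3.
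\]

We need two cases, both with $p'=0$. If $p=(\frac34(q-1),1,1,q)$ and $\nu=0$, then $4\rho=(q^2-3q+14,\ q+11,\ q+11,\ q^2+11q)$ and
\begin{equation}\label{path1}
a_0=(3-q)(4-q),\qquad a_1=a_2=\tfrac12(3-q)(5+q),\qquad a_3=q^2+14q-9 .
\end{equation}
These are positive for $1\leq q<3$. If $p=(0,1,1,q)$, then
\begin{equation}\label{path2}
\begin{gathered}
a_0=4q^2-4q+6-\tfrac12\nu^2,\qquad a_1=a_2=6+2q-2q^2+\tfrac52\nu^2,\\
a_3=4q^2+8q-6-\tfrac72\nu^2 .
\end{gathered}
\end{equation}
These are positive for $q=2$, $0\leq\nu\leq2$, and for $1\leq q\leq2$, $\nu=0$. The values $q=\nu=2$ give the complex hyperbolic metric.

\subsection{Proof of Proposition \ref{glue}}\label{neck}

\textbf{Step 1: the neck.} Start with $p=(0,1,1,1)$. As $r$ increases, move $p$ along the segment in \eqref{path1} from $q=1$ to $q=\frac52$. Keep it there on an interval of length $8T_3$, and then return to $q=1$. Fix the two transitions once and for all, with $|p'|$ small. By \eqref{path1}, the metric \eqref{ansatz} is then admissible wherever $\nu\leq\nu_1$, for a universal $\nu_1>0$.

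At $q=\frac52$ we have $p_0=\frac98$, so $(\log\ell)'=\frac18(-1,-1,11)$. When $\nu=0$ the formulas for $\rho$ are symmetric in the indices $1,2,3$. We may therefore perform the same construction with the index $1$ or $2$ in place of $3$. Perform all three, in the order $1,2,3$. We obtain a metric with collars at both ends whose parameters satisfy
\begin{equation}\label{hit}
\log\ell^{\rm out}-\log\ell^{\rm in}=T_1(11,-1,-1)+T_2(-1,11,-1)+T_3(-1,-1,11)+v .
\end{equation}
Here $v$ is a fixed vector and $T_1,T_2,T_3>0$ are arbitrary.

If $n\ne0$, then $\log\nu$ decreases on the first two long intervals and increases on the third. On the transitions it varies by a bounded amount. Hence
\[
\nu\leq C\max\{\nu(\ell^{\rm in}),\nu(\ell^{\rm out})\}
\]
throughout, with $C\geq1$ universal. Set $\nu_0=\nu_1/C$. The neck is then admissible as soon as $\nu\leq\nu_0$ at its two ends.

\medskip\noindent\textbf{Step 2: matching.} Let $\ell^{\rm out}$ be the parameter of the collar of $X_j$, and let $\ell^{\rm in}$ be that of $g_\ep$ along $N^j$. Put $\Delta=\log\ell^{\rm out}-\log\ell^{\rm in}-v$. The solution of \eqref{hit} is
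\[
T_i=\tfrac1{12}\Big(\Delta_i+\tfrac19(\Delta_1+\Delta_2+\Delta_3)\Big).
\]
Each $\Delta_i$ is bounded below as $\ep\to0$, and their sum tends to $+\infty$. So all $T_i$ are positive for small $\ep$, for every $j$. Attach a rescaled neck to $(W,g_\ep)$ along each $N^j$, and then attach a rescaled copy of $X_j$. \qed

\subsection{Cusps}\label{cusps}

\begin{lem}\label{cusp}
\begin{enumerate}
\item Consider a real hyperbolic cusp whose section is affinely identified, in any way, with $N_0$ or $N_-$. After an admissible modification inside the cusp, it can be truncated at a concave collar.
\item The same holds for a complex hyperbolic cusp whose section is a circle bundle of Euler number $\pm1$ over a torus $D$. The section is identified with $N_1$, with $x_3$ the fibre coordinate. The $x_1$-circle may be chosen to project to any given primitive class in $H_1(D;\Z)$.
\end{enumerate}
\end{lem}

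\begin{proof}
(1) The cusp is $dr^2+e^{2r}k$, $r\leq0$, with $k$ a parallel flat metric. Replace $k$ by a slowly varying path $k_r$ of such metrics, equal to $\sum\theta_i^2$ for $r\ll0$. The sectional curvatures stay close to $-1$.

(2) Complete the given class to a basis of $H_1(D;\Z)$. Two connections on a circle bundle over a torus with the same non-zero constant curvature differ by a gauge transformation and a translation. So the cusp can be written as
\[
dr^2+e^{2r}k+c^2e^{4r}\theta_3^2,\qquad r\leq0,
\]
with $k$ a constant metric in $(x_1,x_2)$. Every $k$ with the same area form gives a complex hyperbolic metric. We may therefore vary $k$ slowly until it is diagonal.

The metric now has the form \eqref{ansatz} with $p=(0,1,1,q)$ and $q=\nu=2$, and $(\log\nu)'=q-2$. As $r$ decreases, slowly raise $q$ slightly above $2$. Keep it there until $\nu$ is as small as we wish. Then slowly lower $q$ to $1$, which multiplies $\nu$ by a fixed factor. By \eqref{path2} the metric remains admissible, and it ends in a concave collar.
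\end{proof}

A concave collar along $N_0$ extends to a real hyperbolic cusp. By part (1), we may therefore change its coordinates by any element of $GL_3(\Z)$. Since every diffeomorphism of $T^3$ is isotopic to a linear one, Proposition \ref{glue} allows arbitrary gluing maps along three-tori.

\section{Collapsible fillings}\label{s3}

In this section we construct two kinds of collapsible manifolds. Let $K$ be obtained from $[0,1]\times N_-$ by collapsing the $x_3$-circles of $\{0\}\times N_-$. It is a disc bundle over the Klein bottle, with $\partial K=N_-$.

\begin{prop}\label{circle}
Let $W$ be a compact four-manifold with a circle action which is free away from finitely many interior fixed points, and whose orbit space is a solid torus $B$. Suppose that $\partial W=N_n$, that the action there is translation in $x_3$, and that the $x_1$-circle projects to the meridian of $B$. Then $W$ is collapsible along its boundary. So is the equivariant blow-up of $W$ at any of the fixed points, and so is $K$.
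\end{prop}

Near a fixed point the action is scalar multiplication on $\mathbb C^2$, and the blow-up is taken with respect to this complex structure. By a \emph{linear torus bundle} we mean the quotient of a flat $\R^2$-bundle with holonomy in $SL_2(\Z)$ by its lattice.

\begin{prop}\label{torus}
Let $\Sigma$ be a compact connected oriented surface whose boundary circles are divided into two non-empty families $\partial_-\Sigma$ and $\partial_+\Sigma$. Let $W\to\Sigma$ be a linear torus bundle whose restriction to each boundary circle is some $N_n$ or $N_-$. Then $W$ is collapsible along the components over $\partial_+\Sigma$.
\end{prop}

Section \ref{deform} contains two deformation lemmas and Section \ref{nut} recalls the Einstein metrics that we insert. The propositions are proved in Sections \ref{pfcircle} and \ref{pftorus}.

\subsection{Two deformation lemmas}\label{deform}

The first lemma is a standard local flexibility statement; compare \cite{GY,BH}.

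\begin{lem}\label{jet}
Let $g_0$ and $g_1$ be admissible metrics near a closed submanifold $S$, with the same $1$-jet along $S$. There is an admissible metric which equals $g_1$ near $S$ and equals $g_0$ outside an arbitrarily small neighbourhood of $S$. It retains the common symmetries of $g_0$, $g_1$ and $S$.
\end{lem}

\begin{proof}
Let $\rho$ be the $g_0$-distance to $S$. Take a cut-off $\zeta=\zeta_0(\log\rho/\log\delta)$ with values in $[0,1]$, equal to $1$ for $\rho\leq\delta^2$ and to $0$ for $\rho\geq\delta$. Then $\rho|\nabla\zeta|+\rho^2|\nabla^2\zeta|\to0$ uniformly as $\delta\to0$. Put $g=g_0+\zeta(g_1-g_0)$. We have $g_1-g_0=O(\rho^2)$, and curvature is affine in the second derivatives of the metric. Hence $A_g=(1-\zeta)A_{g_0}+\zeta A_{g_1}+o(1)$, which is negative definite.
\end{proof}

\begin{lem}\label{funnel}
Let $N$ be a compact strictly convex boundary component of an admissible manifold $(W,g)$, and let $k$ be any metric on $N$. For all large $r_1$, the metric $g$ extends admissibly over an attached copy of $N\times[0,1]$ so that it is homothetic to $dr^2+e^{2r}k$ near the new boundary $\{r=r_1\}$. The extension retains the common symmetries of $g$ and $k$.
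\end{lem}

\begin{proof}
Write $g=dt^2+h_t$ near $N=\{t=0\}$, with $\partial_t$ pointing outwards. Extend it to $t\leq\delta$, keeping $A_g<0$ and $\partial_th_t>0$. Choose a smooth concave function $w(t)$ with $w=1$ for $t\leq0$ and $w=c(\delta-t)$ near $t=\delta$, where $c>0$. Then
\[
\nabla^2w=w''dt^2+\tfrac12w'\partial_th_t\leq0,
\]
and so
\[
A_{w^{-2}g}=A_g+w^{-1}\nabla^2w-\tfrac12w^{-2}|dw|^2g<0 .
\]
With $e^{-r}=\delta-t$, the new metric is $c^{-2}(dr^2+e^{2r}k_r)$ for large $r$, where $k_r\to h_\delta$ exponentially with all derivatives.

For $k_r$ in a compact family of metrics, the sectional curvatures of $dr^2+e^{2r}k_r$ are close to $-1$ whenever $r$ is large and $\partial_rk_r$, $\partial_r^2k_r$ are small. We may thus cut $k_r$ off to $h_\delta$ at large $r$, and then move it slowly along the segment from $h_\delta$ to $k$.
\end{proof}

\subsection{Nuts and bolts}\label{nut}

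Let $\vartheta$ be the standard connection form on the Hopf bundle $S^3\to S^2$, with integral $1$ over each fibre. For $0<\kappa\leq r_0$, define on $(r_0,\infty)\times S^3$
\begin{equation}\label{TN}
\begin{gathered}
g_{\kappa,r_0}=\frac{dr^2}{V}+(r^2-\kappa^2)g_{S^2}+(8\pi\kappa)^2V\vartheta^2,\\
V(r)=\frac r{r^2-\kappa^2}\int_{r_0}^r\frac{(s^2-\kappa^2)(1+3s^2-3\kappa^2)}{s^2}\,ds .
\end{gathered}
\end{equation}
These are the Taub--NUT--AdS and Taub--bolt--AdS metrics, and they satisfy $\Ric=-3g$ \cite{PP,CEJM}. If $r_0=\kappa$, the metric extends smoothly over a point, called the nut, to $\R^4$. If $r_0>\kappa$, its quotient by $\Z_k\subset S^1$ extends smoothly over a two-sphere, called the bolt, when $V'(r_0)=k/(2\kappa)$. This condition reads
\begin{equation}\label{bolt}
1+3(r_0^2-\kappa^2)=\frac{kr_0}{2\kappa},
\end{equation}
and the resulting manifold is a plane bundle of Euler number $\pm k$ over $S^2$.

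For $k=1$ and small $\kappa$, equation \eqref{bolt} has a root $r_0=2\kappa+O(\kappa^3)$. Both for this root and for $r_0=\kappa$,
\begin{equation}\label{limit}
V\to1+r^2\quad\text{in }C^\infty_{\rm loc}(0,\infty)\quad\text{as }\kappa\to0 .
\end{equation}
The case $k=2$ gives the following.

\begin{lem}\label{EH}
Suppose that an oriented admissible orbifold has a singular point modelled on $\R^4/\{\pm1\}$. A small neighbourhood of this point can be replaced admissibly by the disc bundle of Euler number $-2$ over $S^2$.
\end{lem}

\begin{proof}
Let $\kappa_*=6^{-1/2}$. Use normal coordinates and Lemma \ref{jet} to make the metric equal to $g_{\kappa_*,\kappa_*}/\{\pm1\}$ near the point. The tangent spaces may be identified with either orientation.

For $\kappa<\kappa_*$, the number $r_0=(3\kappa)^{-1}-\kappa$ exceeds $\kappa$ and solves \eqref{bolt} with $k=2$. As $\kappa\uparrow\kappa_*$, the metrics $g_{\kappa,r_0}$ converge to $g_{\kappa_*,\kappa_*}$ on compact subsets of $\{r>\kappa_*\}$. Splice the two metrics on a small annulus. The choice of orientation determines the sign of the Euler number.
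\end{proof}

\subsection{Proof of Proposition \ref{circle}}\label{pfcircle}

\textbf{Step 1: the model without fixed points.} On the solid torus let
\[
g_B=dt^2+4\pi^2\sinh^2t\,dx_1^2+\cosh^2t\,dx_2^2,\qquad \varphi=\cosh t .
\]
The warped product $\bar g=g_B+\varphi^2dz^2$ has Ricci eigenvalues $-3$ and $-2-\tanh^2t$, each twice. So the eigenvalues of $12A_{\bar g}$ are $-8+2\tanh^2t$ and $-2-4\tanh^2t$, and $\bar g$ is admissible. At large $t$, cut off $\sinh t$ and $\cosh t$ to $e^t/2$, and end $B$ at a large value $t=t_1$.

The same model, written as
\[
dt^2+\cosh^2t\,(dx_1^2+\ep^2dx_2^2)+4\pi^2\sinh^2t\,dx_3^2
\]
and cut off in the same way, descends to $K$. This proves the assertion about $K$.

\medskip\noindent\textbf{Step 2: twisting.} After an isotopy, the images $b_j\in B$ of the fixed points lie on the core circle $\{t=0\}$. The metric $g_B$ is hyperbolic near $b_j$. If $\rho$ is the distance from $b_j$, then $\varphi$ and $\cosh\rho$ agree to first order at $b_j$. By Lemma \ref{jet}, applied along the $z$-circle over $b_j$, we may alter $\varphi$ so that $\varphi=\cosh\rho$ near $b_j$. There, with $r=\sinh\rho$,
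\begin{equation}\label{local}
\bar g=\frac{dr^2}{1+r^2}+r^2g_{S^2}+(1+r^2)\,dz^2 .
\end{equation}

Over $B\setminus\{b_j\}$ the manifold $W$ is a principal circle bundle, which restricts to a Hopf bundle on small spheres about each $b_j$. Choose a connection form $\vartheta$ which is standard near each $b_j$ and equals $\theta_3$ near the boundary. Put
\[
g_\ep=g_B+\ep^2\varphi^2\vartheta^2 .
\]
In a local trivialisation with rescaled fibre coordinate $z$, this is $g_B+\varphi^2(dz+\ep\alpha)^2$ for a fixed one-form $\alpha$. It converges to $\bar g$, so it is admissible outside fixed small balls about the $b_j$ when $\ep$ is small. It has a convex collar with parameter $e^{t_1}(\pi,\frac12,\frac\ep2)$, for which $\nu=O(\ep)$.

\medskip\noindent\textbf{Step 3: closing up.} Take $\kappa=\ep/(8\pi)$ in \eqref{TN}. Use the nut at a fixed point of $W$, and the bolt with $k=1$ at a point that is to be blown up. By \eqref{limit}, this metric and $g_\ep$ both converge to \eqref{local} over a fixed annulus about $b_j$. Splice them there. \qed

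\subsection{Proof of Proposition \ref{torus}}\label{pftorus}

The surface $\Sigma$ is obtained from an annular neighbourhood of $\partial_-\Sigma$ by attaching bands. We build a metric on the annuli with a spike at each foot of a band, and then join the spikes in pairs. All metrics below are invariant under fibre translations and under the fibrewise map $-1$.

\medskip\noindent\textbf{Step 1: annuli with spikes.} Over a circle of $\partial_-\Sigma$, put $s=Lx_1$ with $L$ large. Mark points $s_j$, at mutual distances at least $10$, for the feet of the bands. For $0<y\leq4$ consider
\[
g=y^{-2}\big(dy^2+ds^2+dx_2^2+(dx_3+n\sigma\,dx_2)^2\big),\qquad\sigma=\frac{s-\psi(y,s)}{L}.
\]
Here $\psi$ is $L$-periodic in $s$ and bounded in $C^2$ independently of $L$. It vanishes near $y=4$, and it equals $s-s_j$ on the window $\{|s-s_j|\leq4,\ y\leq3\}$.

Over each window $\sigma$ is constant, so $g=y^{-2}(dy^2+ds^2+H_j)$ is hyperbolic, with $H_j$ a constant metric of determinant one on the fibre. On $\{1\leq y\leq4\}$, the metric is locally within $O(1/L)$ of a hyperbolic metric in $C^2$. For large $L$ it is therefore admissible in both regions, and it has a concave collar along $\{y=4\}$.

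Choose a function $b(s)$ such that
\begin{itemize}
\item $b=|s-s_j|^{4/3}$ for $|s-s_j|\leq1$, and $1\leq b\leq3$ elsewhere;
\item $b=3$ at distance at least $3$ from all the $s_j$;
\item $b$ is smooth with $b''>-2$ away from the $s_j$.
\end{itemize}
Restrict $g$ to $\{y\geq\beta(s)\}$, where $\beta=\sqrt b$. Over the windows, the principal curvatures of the boundary $\{y=\beta\}$ are
\[
(1+\beta'^2)^{-1/2}\ \text{ (twice)}\qquad\text{and}\qquad(1+\tfrac12b'')(1+\beta'^2)^{-3/2}.
\]
Elsewhere they are $1+O(1/L)$. So this boundary is strictly convex.

The region has an infinite spike at each $s_j$. In the coordinates given by $s-s_j=e^{-u}\tanh x$ and $y=e^{-u}/\cosh x$, the spike is
\begin{equation}\label{spike}
\{u\geq0,\ F(|x|)\leq e^{-u/2}\},\qquad g=dx^2+\cosh^2x\,(du^2+e^{2u}H_j),
\end{equation}
where $F(x)=\sinh x\,\cosh^{1/2}x$.

\medskip\noindent\textbf{Step 2: bands.} Trivialise the bundle over a band. The two spikes to be joined then determine constant metrics $H_-$ and $H_+$ of determinant one on $T^2$. Choose a smooth function $\phi$ on $\R$ with $\phi=-|t|$ for $|t|\geq1$. Let $H(t)$ be a path of constant metrics of determinant one, with $H=H_\pm$ for $\pm t\geq2$. For a parameter $T>3$, put
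\[
h=dt^2+e^{2T+2\phi}H(t)\qquad\text{on }\R\times T^2 .
\]
The local geometry of $h$ does not depend on $T$, and its scalar curvature is
\[
R_h=-4\phi''-6\phi'^2-\tfrac14\tr\big((H^{-1}H')^2\big).
\]
The last trace is the squared speed of the path. We choose the path to move so fast on $[-1,1]$ that $R_h<0$ everywhere. For $|t|\geq2$, the metric $h$ is hyperbolic.

Let $E_h$ be the trace-free Ricci tensor of $h$. For a function $\Lambda(t)$, set
\[
Q=E_h+\Lambda h,\qquad g=dx^2+\cosh^2x\;h+x^2(Q-h).
\]
Then $g=dx^2+h+x^2Q+O(x^4)$, and $\{x=0\}$ is totally geodesic. Along it,
\[
\Ric_g=-(\tr_hQ)\,dx^2+\Ric_h-Q=-3\Lambda\,dx^2+(\tfrac13R_h-\Lambda)h .
\]
Hence $R_g=R_h-6\Lambda$ there, and
\begin{equation}\label{band}
2A_g=-\big(2\Lambda+\tfrac16R_h\big)dx^2+\tfrac16R_h\,h\qquad\text{along }\{x=0\}.
\end{equation}

Put $w=e^{-\phi/2}$. Choose $\Lambda\geq1$, with $\Lambda=1$ for $|t|\geq3$, such that
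\begin{equation}\label{Lam}
2\Lambda+\tfrac16R_h>0\qquad\text{and}\qquad wQ-\nabla_h^2w>0 .
\end{equation}
For $|t|\leq2$ it suffices to take $\Lambda$ large. For $|t|\geq2$ any $\Lambda\geq1$ will do, because there $R_h=-6$, $E_h=0$, and the eigenvalues of $w^{-1}\nabla^2_hw$ are $\frac14,-\frac12,-\frac12$.

Now restrict $g$ to the band
\[
\{|t|\leq T,\ F(|x|)\leq\delta\,w(t)\},\qquad\delta=e^{-T/2}.
\]
For $3\leq|t|\leq T$, the substitution $u=T-|t|$ identifies the band with the initial parts of the two spikes \eqref{spike}. So it is hyperbolic there, with strictly convex sides.

For $|t|\leq3$, the sides are $|x|=\delta w+O(\delta^3)$. Their second fundamental form is $\delta(wQ-\nabla_h^2w)+O(\delta^2)$. By \eqref{band} and \eqref{Lam}, this part is also admissible with strictly convex sides when $T$ is large.

Replace each pair of spikes by such a band. We obtain an admissible metric on $W$ with concave collars over $\partial_-\Sigma$ and strictly convex boundary over $\partial_+\Sigma$.

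\medskip\noindent\textbf{Step 3: collapsing.} Apply Lemma \ref{funnel} over $\partial_+\Sigma$ with $k=\sum\theta_i^2$. For large $r_1$ this produces convex collars, since $\nu=|n|e^{-r_1}$. By invariance, the metric is the sum of a metric on $\Sigma$ and a family of flat metrics on the fibres. Multiply the fibre metrics by $\ep^2$. This does not change the local geometry. It replaces each collar parameter $(\ell_1,\ell_2,\ell_3)$ by $(\ell_1,\ep\ell_2,\ep\ell_3)$, and leaves $\nu$ unchanged. \qed

\section{Topological analysis and proofs of Theorems \ref{A} and \ref{B}}\label{s4}

\subsection{Preliminaries and set-up}

We use standard facts on elliptic surfaces, surgery and the classification of four-manifolds, all of which can be found in \cite{GS}.

Let $P$ be a fibred neighbourhood of a nodal fibre in an elliptic fibration with a section. Then $\partial P=N_1$, the $x_3$-circle is the vanishing cycle, and the $x_1$-circle bounds the section. Translation along the vanishing cycle extends to a circle action on $P$ which is free except at the node, and whose orbit space is a solid torus. (In the Tate model $\mathbb C^*/t^{\Z}$ it is multiplication by unit complex numbers.) So $P$ is collapsible by Proposition \ref{circle}. We have $\chi(P)=1$ and $\tau(P)=0$. The map $\pi_1(\partial P)\to\pi_1(P)=\Z$ is onto, with kernel normally generated by the $x_1$- and $x_3$-circles.

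Propositions \ref{glue}, \ref{circle} and \ref{torus} now give the following.

\begin{lem}\label{lef}
Let $W$ be as in Proposition \ref{torus}. If some of its boundary components over $\partial_-\Sigma$ are filled with copies of $P$ or $K$, the result is still collapsible along the components over $\partial_+\Sigma$.
\end{lem}

It is convenient to keep a torus available for further gluing.

\begin{defn}
A closed oriented simply connected four-manifold $Y$ is \emph{marked} if it contains a copy $U$ of $T^2\times D^2$ such that $Y^\circ=Y\setminus\operatorname{int}U$ has an admissible metric with a concave collar. The \emph{type} of $Y$ is $(b^+(Y),b^-(Y))$. The \emph{meridian} $\mu$ is the class of $\{\mathrm{pt}\}\times\partial D^2$; it normally generates $\pi_1(Y^\circ)$.
\end{defn}

A marked manifold is admissible, because $T^2\times D^2$ is collapsible by Proposition \ref{circle}.

Apply Proposition \ref{torus} to the trivial bundle over a disc with two holes, and glue the result to $Y^\circ$. This shows that the complement of two parallel copies of $U$ also has an admissible metric with concave collars. We can fill one of them with a collapsible manifold and use the other as a new marking. Consequently:
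\begin{equation}\label{keep}
\parbox{0.82\textwidth}{\emph{If $Y$ is marked, $W$ is collapsible along $\partial W=T^3$, and $Y^\circ\cup W$ is simply connected, then $Y^\circ\cup W$ is marked.}}
\end{equation}

\subsection{Three initial examples}

We use two known hyperbolic spaces.

The first is due to Ivan\v si\'c \cite{Iv1,Iv2}; the description below is taken from the introduction and Theorem 1 of \cite{Mar}. There is a link $\mathcal L$ of five tori $T_1,\dots,T_5$ in the standard sphere $S^4\subset\R^5$ whose complement has a complete finite-volume hyperbolic metric, with three-torus cusps. Each coordinate reflection of $\R^5$ preserves each $T_i$ and restricts to a hyperbolic isometry. The torus $T_5$ lies in the equator orthogonal to $e_5$, and $\pm e_5\notin\mathcal L$.

The second is due to Hirzebruch \cite{Hir}; see also \cite{Hol,DS}. Let $\zeta=e^{i\pi/3}$. In the abelian surface $\mathbb C^2/\Z[\zeta]^2$, the four elliptic curves
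\[
\{z_2=0\},\qquad\{z_1=0\},\qquad\{z_2=z_1\},\qquad\{z_2=\zeta z_1\}
\]
meet only at the origin. Let $S$ be the blow-up at the origin, and let $D_1,\dots,D_4$ be their proper transforms, so that $D_i^2=-1$. Then $S\setminus\bigcup D_i$ has a complete finite-volume complex hyperbolic metric, whose cusps are punctured tubular neighbourhoods of the $D_i$.

\begin{lem}\label{seeds}
The standard sphere $S^4$ is marked. There are marked manifolds $Y_2$ and $Y_3$ of types $(0,2)$ and $(0,3)$. Moreover, some primitive class in $\pi_1(\partial Y_3^\circ)$ is trivial in $\pi_1(Y_3^\circ)$.
\end{lem}

\begin{proof}
\textbf{Step 1: the sphere.} Apply Lemma \ref{cusp} to the five cusps of $S^4\setminus\mathcal L$. Fill four of them with the tubular neighbourhoods of $T_1,\dots,T_4$, using Propositions \ref{glue} and \ref{circle}. The neighbourhood of $T_5$ is the marking.

\medskip\noindent\textbf{Step 2: type $(0,2)$.} Let $\iota=\operatorname{diag}(-1,-1,-1,-1,1)$. It preserves orientation and fixes only $\pm e_5$, so it acts freely on each $T_i$. The quotient $(S^4\setminus\mathcal L)/\iota$ is a hyperbolic orbifold with five cusps and two singular points of type $\R^4/\{\pm1\}$.

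Let $\mu_i$ be the meridian of $T_i$. The quotient of the $i$th cusp group by $\mu_i$ is the torsion-free group $\pi_1(T_i/\iota)$, so $\mu_i$ is primitive. There are two cases.
\begin{itemize}
\item If $\iota$ preserves $\mu_i$, it is a free orientation-preserving involution of $T_i$. It then acts trivially on $H_1(T_i)$, so its linear part on the cusp section is unipotent, hence trivial. The quotient section is $N_0$, and we fill it with $T^2\times D^2$ so as to kill $\mu_i$.
\item If $\iota$ reverses $\mu_i$, the quotient section is $N_-$ and $\mu_i$ lies in its fibre. We take $\mu_i$ as the $x_3$-circle and fill with $K$.
\end{itemize}
The first case holds for $T_5$. Indeed, each of the first four reflections fixes a point of the equator outside $T_5$, and so preserves both sides of $T_5$ in the equator.

By van Kampen's theorem, the filled space has the same fundamental group as $S^4/\iota$. It also has the same Euler characteristic. As $S^4/\iota$ is the suspension of $\mathbb{RP}^3$, the filled space is simply connected with $\chi=2$.

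Resolve both singular points by Lemma \ref{EH}. The result $Y_2$ is simply connected with $\chi=4$, and it contains two disjoint spheres of self-intersection $-2$. So it has type $(0,2)$. It is marked by the fifth filling.

\medskip\noindent\textbf{Step 3: type $(0,3)$.} The vectors
\[
\gamma_1=(1,0),\qquad\gamma_2=(0,1),\qquad\gamma_3=(\zeta,\zeta),\qquad\gamma_4=(1,\zeta)
\]
are primitive classes in $H_1(D_1),\dots,H_1(D_4)$ respectively. They generate $\pi_1(S)=\Z[\zeta]^2$. Apply Lemma \ref{cusp}(2) with these classes, and replace the tubular neighbourhood of each $D_i$ by a copy of $P$. This kills the meridian of $D_i$ and the class $\gamma_i$, so the resulting closed manifold is simply connected.

We have $\chi(S)=1$ and $\tau(S)=-1$. Each removed neighbourhood has $\chi=0$ and $\tau=-1$. By Novikov additivity, the new manifold has $\chi=5$ and $\tau=3$. Reversing the orientation gives $Y_3$, of type $(0,3)$.

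Let $U$ be a neighbourhood of a regular fibre in the first copy of $P$. By Lemma \ref{lef}, $P\setminus\operatorname{int}U$ is collapsible along $\partial P$, with a concave collar along $\partial U$. So $U$ is a marking. The vanishing cycle on $\partial U$ is primitive and bounds a disc in $P\setminus\operatorname{int}U$.
\end{proof}

\subsection{Operations on marked manifolds}

\begin{lem}\label{sum}
If $Y$ is marked, then so are
\[
Y\#(S^2\times S^2),\qquad Y\#\CP\#\CPb,\qquad Y\#\CP\#2\CPb,\qquad Y\#2\CP\#\CPb .
\]
\end{lem}

\begin{proof}
Write $U=B\times S^1$, with $B$ a solid torus and the circle acting on the last factor. Remove an invariant neighbourhood $D^3\times S^1$ of an orbit. Glue in $S^2\times D^2$ equivariantly, where the circle rotates both factors with weight one. The result $W$ has a solid torus as orbit space. It has two fixed points, whose complex structures induce opposite orientations. By Proposition \ref{circle}, $W$ and its blow-up at either point are collapsible.

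The manifold $Y^\circ\cup W$ is obtained from $Y$ by surgery on a circle. Since $Y$ is simply connected, the two framings of this circle give $Y\#(S^2\times S^2)$ and $Y\#\CP\#\CPb$. Both framings occur, since we may change the product structure of $U$ by rotating $D^2$ once along the circle. Blowing up one or other fixed point adds a summand $\CPb$ or $\CP$. Now apply \eqref{keep}.
\end{proof}

\begin{lem}\label{half}
If there is a marked manifold of type $(a,b)$, then there is one of type $(a+1,b+5)$.
\end{lem}

\begin{proof}
The rational elliptic surface has monodromy factorisation $(\alpha\beta)^6$, where the cycles of the Dehn twists $\alpha,\beta$ generate $\pi_1(T^2)$ and $(\alpha\beta)^3=-I$. It is therefore the union of two copies of a fibration $Z\to D^2$ with six nodal fibres. We have $\partial Z=N_-$, $\chi(Z)=6$ and $\tau(Z)=-4$.

Let $W$ be $Z\cup K$ with a neighbourhood of a regular fibre removed. By Lemma \ref{lef}, $W$ is collapsible along $\partial W=T^3$. Since $\chi(K)=0$ and $H_2(K;\mathbb Q)=0$, we have $\chi(W)=6$ and $\tau(W)=-4$.

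The vanishing cycles kill the fundamental group of the fibre in $W$. The part of $W$ inside $Z$ fibres over an annulus, and $\pi_1(\partial K)\to\pi_1(K)$ is onto. Hence $\pi_1(\partial W)\to\pi_1(W)$ is onto.

Glue $W$ to $Y^\circ$, compatibly with the orientations, so that $\mu$ goes to a primitive class of the fibre. The fundamental group of the result is a quotient of $\pi_1(Y^\circ)$ in which $\mu$ is trivial, so it is trivial. Passing from $Y$ to the new manifold changes $(\chi,\tau)$ by $(6,-4)$. Now apply \eqref{keep}.
\end{proof}

\begin{lem}\label{spin}
For each $m\geq1$ there are both spin and non-spin marked manifolds of type $(4m,20m)$.
\end{lem}

\begin{proof}
Let $E(2m)$ be the elliptic surface with a section and $24m$ nodal fibres. It is spin, with $\chi=24m$ and $\tau=-16m$. The complement $W$ of a neighbourhood of a regular fibre is simply connected, and it is collapsible by Lemma \ref{lef}. Take $Y=S^4$. For every gluing compatible with the orientations, $Y^\circ\cup W$ is simply connected. It is therefore marked, of type $(4m,20m)$.

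The translation-invariant framing identifies the spin structures on $T^3$ with $\operatorname{Hom}(\Z^3,\Z_2)$. A structure which extends over a filling by $T^2\times D^2$ is non-zero, and $SL_3(\Z)$ permutes the seven non-zero structures transitively.

The unique spin structure of $W$ is thus non-zero on $\partial W$, and the spin structure of $S^4$ is non-zero on $\partial Y^\circ$. A gluing which matches them gives a spin manifold. On the other hand, $Y^\circ$ has only two spin structures, because $H_1(Y^\circ)=\Z$. So there is also a gluing which matches the structure of $W$ with neither of them, and this gives a non-spin manifold.
\end{proof}

\begin{lem}\label{onesix}
There is a marked manifold of type $(1,6)$.
\end{lem}

\begin{proof}
Apply Proposition \ref{torus} to the trivial bundle over a pair of pants, with two circles in $\partial_+\Sigma$. Attach $Y_2^\circ$ and $Y_3^\circ$ to the corresponding components by Proposition \ref{glue}. Filling the third component with $T^2\times D^2$ gives $Y_2^\circ\cup Y_3^\circ$, where the gluing map is at our disposal.

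Choose it compatibly with the orientations, so that the meridian of $Y_2$ goes to the primitive class in Lemma \ref{seeds}. Then the image of $\pi_1(Y_2^\circ)$ in the fundamental group of the union is trivial. Hence so is the meridian of $Y_3$, and so is the image of $\pi_1(Y_3^\circ)$. The union is therefore simply connected and marked. It has $\chi=4+5$ and $\tau=-2-3$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

For part (1), apply Lemma \ref{cusp} to each cusp, taking the filling curve as the $x_1$-circle. Then attach $T^2\times D^2$ by Propositions \ref{circle} and \ref{glue}. Part (2) follows from Lemma \ref{seeds}.

Part (3) follows by applying Lemma \ref{sum} repeatedly to $S^4$. Indeed, every $(a,b)$ with $a\leq2b$ and $b\leq2a$ is a sum of copies of $(1,1)$, $(1,2)$ and $(2,1)$. \qed

\subsection{Proof of Theorem \ref{B}}

The implication (3)$\Rightarrow$(2) is immediate, and (2)$\Rightarrow$(1) follows from \eqref{GB}. Assume (1). Orient $X$ so that $a=b^+(X)\leq b=b^-(X)$. Then $2\chi-3|\tau|=4+5a-b$, so (1) says that $b\leq5a+3$. Write $b-a=4i+k$ with $0\leq k\leq3$. Then $0\leq i\leq a$, and with $j=a-i$ we have
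\begin{equation}\label{decomp}
(a,b)=(0,k)+j(1,1)+i(1,5).
\end{equation}
By the theorems of Freedman \cite{Fre} and Donaldson \cite{Don}, a closed simply connected smooth four-manifold is determined up to homeomorphism by its type and by whether it is spin. It suffices to find a marked manifold that agrees with $X$ in these two respects.

\medskip\noindent\textbf{Case 1: $b-a\not\equiv0\pmod{16}$.} By Rokhlin's theorem, no simply connected smooth manifold of type $(a,b)$ is spin. So we need only realise the type. Lemmas \ref{sum} and \ref{half} allow us to add $(1,1)$ and $(1,5)$, and we use \eqref{decomp}.
\begin{itemize}
\item If $k=0$, $2$ or $3$, start from $S^4$, $Y_2$ or $Y_3$ respectively.
\item If $k=1$ and $j\geq1$, start from $\CP\#2\CPb$, of type $(1,2)$.
\item If $k=1$ and $j=0$, then $i\geq1$ because $b_2(X)\ne1$. Start from the manifold of type $(1,6)$ in Lemma \ref{onesix}.
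\end{itemize}

\noindent\textbf{Case 2: $b-a=16m$.} Then $(a,b)=(4m,20m)+j(1,1)$. If $m\geq1$, take the manifold of Lemma \ref{spin} that is spin exactly when $X$ is, and add $j$ copies of $S^2\times S^2$ by Lemma \ref{sum}. If $m=0$, then $X$ is homeomorphic to $S^4$, $\#^j(S^2\times S^2)$ or $j\CP\#j\CPb$, and Theorem \ref{A} applies. \qed

\subsection{Proof of Corollary \ref{C}}

The congruence holds for every closed oriented four-manifold, and the inequality follows from \eqref{GB}. Conversely, the two conditions imply that $\chi-|\tau|$ is positive and even. So there are $a,b\geq0$ with $a+b=\chi-2$ and $a-b=\tau$. If $a+b\neq1$, apply Theorem \ref{B} to $a\CP\#b\CPb$. The remaining pairs $(3,\pm1)$ are realised by Mumford's fake projective plane \cite{Mum} with its two orientations; it is complex hyperbolic, hence admissible. \qed

\end{document}
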